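\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title{Deformations of special Lagrangians\\ with non-isolated singularities}
\author{Claude}
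\date{Autonomous unpublished manuscript}

\begin{abstract}
This article extends McLean's deformation theorem to compact special Lagrangians which are singular along a submanifold of any dimension. Isolated singularities were treated by Joyce. When the transverse cone is stable in his sense, the moduli space is a smooth manifold of dimension $b_1$, and the special Lagrangian survives every small deformation of the ambient structure that cohomology permits. When the cone is not stable and the singular set has positive dimension, persistence is obstructed in infinite codimension. The proof moves the singular set by fiberwise Hamiltonian flows. These lose derivatives, and the equation is solved by a Nash-Moser theorem with quadratic error.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Special Lagrangian submanifolds were introduced by Harvey and Lawson \cite{HL} as a class of volume minimizers in Calabi-Yau manifolds. In the smooth case their deformation theory is as simple as one could hope. McLean \cite{Mc} proved that the deformations of a compact special Lagrangian $X$ are unobstructed and form a manifold of dimension $b_1(X)$, and the same argument shows that $X$ persists when the ambient structure is perturbed. Most of the intended applications, however, involve singular special Lagrangians. For example, the torus fibrations predicted by Strominger, Yau and Zaslow \cite{SYZ} must in general have singular fibers. It is therefore a basic problem to decide which singularities survive a perturbation.

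For isolated conical singularities there is a complete deformation theory, due to Joyce \cite{J2,J5}. Each cone contributes a finite-dimensional obstruction space, whose dimension is called its stability index. The cone is called stable if this index is zero, and for such cones the conclusions of McLean's theorem remain true. The main example is the Harvey-Lawson cone over $T^2$ in $\C^3$, and others were found by Ohnita \cite{Oh}.

In complex dimension four and above, these same cones occur transversally along singular sets of positive dimension, as they do in the fibrations constructed by Gross \cite{Gr}. Much less is known in this situation. Collins and Li \cite{CL} proved that a class of cylindrical tangent cones $C\times\R^k$ are unique. He \cite{He} constructed special Lagrangians by deforming branched double covers. The closest work to ours is that of Rosario-Ortega \cite{RO}, who used the calculus of edge-degenerate operators to describe a moduli space of special Lagrangians with edges, which is a finite-dimensional manifold provided an obstruction space vanishes. To our knowledge, it has remained open whether there is a condition on the cone under which the theorems of McLean and Joyce extend to non-isolated singularities. We show here that stability is such a condition, and that it is also necessary.

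The difficulty is that the linearized equation has an infinite-dimensional cokernel as long as the singular set is held fixed. The device of absorbing such a cokernel by moving the singular set was developed for multivalued harmonic spinors and functions by Takahashi \cite{Ta}, Donaldson \cite{Do} and Parker \cite{Pa}. Mazzeo and Parker \cite{MP} carry it out for minimal submanifolds with boundary near a product $S^1\times C$ in flat space. We use their technique of translating and rotating the cone by amounts which vary along the singular set, within a Nash-Moser scheme on weighted $b$-Sobolev spaces. Their theorem requires all low eigensections of the Jacobi operator of the link to come from Euclidean isometries. This fails for the $T^2$-cone, because of the harmonic one-forms on its link.

\subsection{Main Results}
An \emph{almost Calabi-Yau manifold} $(M,J,\omega,\Omega)$ is a K\"ahler manifold of complex dimension $m$, not necessarily compact, with a nowhere vanishing holomorphic $m$-form $\Omega$. A real $m$-dimensional submanifold is \emph{special Lagrangian} if $\omega$ and $\im\Omega$ vanish on it. It is then oriented by $\re\Omega$.

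Fix $3\le n\le m$ and put $k=m-n$. Let $C\subset\C^n$ be a special Lagrangian cone, other than a plane, whose link $\Sigma$ is smooth and connected. Write $\HH_\delta$ for the space of harmonic functions on $C$ which are homogeneous of degree $\delta$. Constants, real linear functions, and the quadratic Hamiltonians $\mu(R)$ of elements $R\in\mathfrak{su}(n)$ are all harmonic on $C$ \cite{J2}. Restriction to $C$ thus defines a map
\begin{equation}\label{restr}
\R\oplus(\C^n)^*\oplus\mathfrak{su}(n)\longrightarrow\bigoplus_{0\le\delta\le2}\HH_\delta .
\end{equation}
A Hamiltonian which vanishes on $C$ has a flow preserving $C$, and $C$ is not invariant under any translation. Hence the kernel of \eqref{restr} is the Lie algebra of the stabilizer of $C$ in $SU(n)$.

\begin{defn}[Joyce \cite{J2}]
The cone $C$ is {\bf stable} if \eqref{restr} is surjective.
\end{defn}

Let $S\subset M$ be a closed isotropic submanifold of dimension $k$, possibly disconnected. Then $E=(TS\oplus JTS)^\perp$ is a Hermitian bundle of rank $n$ over $S$. A \emph{cone field of type $C$} is a subset $\mathbf C=\bigcup_yC_y\subset E$ which becomes the constant cone $C$ in suitable local unitary trivializations. We write points of $\mathbf C$ as $(y,z)$, with $z=r\sigma$ and $\sigma\in\Sigma$. For $\gamma\in\R$, let $\A^\gamma$ be the space of functions $f$ such that $r^{-\gamma}f$, and all of its iterated derivatives by $r\del_r$, $\del_\sigma$ and $\del_y$, lie in $L^2(r^{-1}dr\,d\sigma\,dy)$.

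\begin{defn}\label{edgedef}
A compact connected set $X\subset M$ has {\bf edge singularities of type $C$} along $S\subset X$ if $X'=X\setminus S$ is a smooth $m$-dimensional submanifold which near $S$ is parametrized by
\[
(y,z)\longmapsto\exp_y\big(z+v_0(y,z)\big),\qquad (y,z)\in\mathbf C,\quad 0<|z|<r_0 .
\]
Here $\mathbf C$ is a cone field of type $C$, and $v_0(y,z)\in T_yM$ belongs to $\A^{1+\e}$ for some $\e>0$. We call $X$ special Lagrangian if $X'$ is.
\end{defn}

Since $\e$ may be decreased, it is equivalent to ask for pointwise bounds on $v_0$ and its derivatives. We fix any admissible $\e<1/2$ so small that distinct degrees $\delta\in[0,3]$ with $\HH_\delta\ne0$ differ by more than $\e$. A second such set $\widetilde X$ is said to be \emph{near} $X$ if
\begin{equation}\label{near}
\widetilde X=\Psi\big(\{\exp_p v(p):p\in X\}\big),
\end{equation}
where $\Psi$ is an embedding of a fixed neighborhood of $X$ which is $C^\infty$-close to the identity, and $v$ is small in $\A^{1+\e}$. Its singular set $\Psi(S)$ is thus free to move. A family of such sets is \emph{smooth} if $\Psi$ and $v$ can be chosen to depend smoothly on the parameters.

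Now let $(J^s,\omega^s,\Omega^s)$, for $s$ near $0\in\R^d$, be a smooth family of almost Calabi-Yau structures passing through the given one. For $X$ to persist it is clearly necessary that
\begin{equation}\label{cohom}
[\omega^s]\big|_X=0\in H^2(X;\R),\qquad\int_X\im\Omega^s=0 .
\end{equation}
Our first result is that for stable cones there is no other obstruction.

\begin{thm}\label{maina}
Let $X$ be a special Lagrangian with edge singularities of type $C$, where $C$ is stable, and suppose \eqref{cohom} holds. Then there is a smooth family $X_{s,a}$, parametrized by a neighborhood of the origin in $\R^d\times H^1(X;\R)$ and with $X_{0,0}=X$, such that the following hold.
\begin{enumerate}
\item[(I)] $X_{s,a}$ is special Lagrangian for $(J^s,\omega^s,\Omega^s)$.
\item[(II)] $X_{s,a}$ has edge singularities of type $C$ along a smooth submanifold isotopic to $S$.
\item[(III)] For $s$ small, every special Lagrangian for $(J^s,\omega^s,\Omega^s)$ which has edge singularities of type $C$ and is sufficiently near $X$ equals $X_{s,a}$ for exactly one $a$.
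\end{enumerate}
In particular, the moduli space of special Lagrangians with edge singularities of type $C$ is, near $X$, a smooth manifold of dimension $b_1(X)$.
\end{thm}

The cohomology here is that of the singular space $X$, and not of $X'$. When $k=0$ this is Joyce's theorem. In that case an unstable cone imposes only finitely many conditions on the ambient structure. Our second result shows that when $k\ge1$ it imposes infinitely many.

\begin{thm}\label{mainb}
Let $X$ be a special Lagrangian with edge singularities of type $C$, where $C$ is not stable and $\dim S\ge1$. Then there is a closed subspace $\mathcal K\subset C_c^\infty(M\setminus S)$ of infinite codimension with the following property. If $\varphi\notin\mathcal K$, there is no smooth family $X_s$, with $X_0=X$, of special Lagrangians for $(J,\omega+s\,dd^c\varphi,\Omega)$ with edge singularities of type $C$.
\end{thm}

Both alternatives occur among the singular fibers of the fibrations in \cite{Gr}. Let
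\begin{equation}\label{example}
\begin{split}
M_n&=\{(z,w)\in\C^n\times\C: e^w=1+z_1\cdots z_n\},\\
Y_n&=\{(z,w)\in M_n:|z_1|=\dots=|z_n|,\ w\in i[0,2\pi]\}.
\end{split}
\end{equation}
Give $M_n$ the Euclidean K\"ahler form in the local coordinates $z$, and $\Omega=i^{-n}e^{-w}dz_1\wedge\dots\wedge dz_n$. The image of $Y_n$ in $\C^n$ is the most singular fiber of Gross's fibration of $\{z_1\cdots z_n\neq-1\}$. Passing to the cover $M_n$ separates its two branches at the origin.

\begin{cor}\label{syz}
Let $Z$ be a smooth, closed, connected special Lagrangian of dimension $k\ge1$ in an almost Calabi-Yau manifold $M'$, for instance $T^k\subset(\C^*)^k$. Let $X=Y_n\times Z\subset M_n\times M'$.
\begin{enumerate}
\item[(A)] If $n=3$, then under every small deformation satisfying \eqref{cohom}, $X$ persists as a $b_1(Z)$-dimensional family of special Lagrangians, each singular along two copies of $Z$.
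\item[(B)] If $n\ge4$, then the conclusion of Theorem \ref{mainb} holds for $X$.
\end{enumerate}
\end{cor}

Thus in every dimension $m\ge4$, singular sets of dimension $m-3$ survive arbitrary small perturbations of the K\"ahler potential, including those which destroy all symmetry and product structure.

The proof of Theorem \ref{maina} rests on two observations. First, the motions of the singular set and of its cones are generated by Hamiltonians which are polynomials of degree at most two on the fibers of $E$. These act pointwise along $S$, and for a stable cone they account for every term of order at most two in the expansion of a solution of a scalar Laplace equation on $X'$. We can therefore solve that equation in the energy space and read off the motion of $S$ afterwards, without having to describe the cokernel. Second, away from exact solutions the linearization contains an additional term which is more singular than the equation allows. This term is proportional to the error, and a local parametrix removes its singular part.

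\begin{rem}
Both theorems concern deformations which keep the cone type fixed. We do not consider desingularizations, cones whose isometry type varies along $S$, or singular sets with more than one level of strata.
\end{rem}

\subsection{Outline}
Section \ref{spaces} collects the facts we need about function spaces and states the Nash-Moser theorem. Section \ref{deformations} parametrizes the singular Lagrangians near $X$ and defines the nonlinear operator. Section \ref{linear} studies its linearization. Stability is first used in Section \ref{cancel}, where we construct an approximate inverse and prove Theorem \ref{maina}. Section \ref{unstable} proves Theorem \ref{mainb} and Corollary \ref{syz}.

\section{Function Spaces and Nash-Moser Theory}\label{spaces}

\subsection{Conormal Spaces}
We identify the part of $X'$ near $S$, called the \emph{collar}, with $\{0<r<r_0\}\subset\mathbf C$ by Definition \ref{edgedef}, and extend $r$ to a positive function on $X'$. In the variable $\log r$, the manifold $X'$ has cylindrical ends. Let $H^l_b$ and $C^l_b$ be the Sobolev spaces and the spaces of bounded $C^l$ functions for a cylindrical metric. We use the graded Fr\'echet spaces
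\[
\A^\gamma=\bigcap_l r^\gamma H^l_b(X'),\qquad\B=\bigcap_l C^l_b(X').
\]
A tensor on $X'$ belongs to one of these if its components in the frame
\begin{equation}\label{frame}
\del_r,\qquad r^{-1}\del_\sigma,\qquad\del_y
\end{equation}
do. This frame is comparable to an orthonormal one for the induced metric. We write $\vol=\re\Omega|_{X'}$ and $\dv$ for the divergence with respect to $\vol$. Both $d$ and $\dv$ map $\A^\gamma$ to $\A^{\gamma-1}$. For $\gamma>-n$, we let $\A^\gamma_0\subset\A^\gamma$ be the functions with $\int f\,\vol=0$.

We use the terminology of Hamilton \cite{Ha}. The spaces $\A^\gamma$ and $\A_0^\gamma$ are tame, as one sees from the dyadic spectral projections of the cylindrical Laplacian. The following facts are consequences of the Sobolev and interpolation inequalities on a manifold with cylindrical ends.
\begin{enumerate}
\item The inclusions $\A^\gamma\subset r^\gamma\B\subset\A^{\gamma'}$, for $\gamma'<\gamma$, and the product $\B\times\A^\gamma\to\A^\gamma$, are tame.
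\item The substitution $(G,v)\mapsto G(\cdot,v(\cdot))\in\B$ is a smooth tame map. Here $v\in\B$, and $G(p,v)$ is bounded together with all its derivatives in $v$ and its cylindrical derivatives in $p$.
\item $C_c^\infty(X')$ is dense in $\A^\gamma$.
\end{enumerate}
We also use that compositions and flows on compact manifolds are smooth tame maps \cite[Part II]{Ha}. Apart from the solution operators of Section \ref{linear}, every map below is built from finitely many of these operations.

\begin{rem}\label{reparam}
Definition \ref{edgedef} is insensitive to the parametrization, in the following sense. Let $\Psi$ be an ambient diffeomorphism taking $S$ to $\widetilde S$, and each $T_yS\oplus C_y$ to $T_{\Psi(y)}\widetilde S\oplus\widetilde C_{\Psi(y)}$ for a cone field $\widetilde{\mathbf C}$. Write $d\Psi(z)=Bz+\widetilde z$ accordingly. Using a unitary connection which preserves $\widetilde{\mathbf C}$, let $\theta(y,z)$ be the parallel transport of $\widetilde z$ along the geodesic of $\widetilde S$ with initial velocity $Bz$, for unit time. Then $\theta$ is a diffeomorphism of collars which is smooth up to $r=0$ in polar coordinates, so it preserves each $\A^\gamma$. Moreover $\Psi\circ\exp=\exp\circ\,\theta$ modulo $r^2\B\subset\A^{1+\e}$.
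\end{rem}

\subsection{The Implicit Function Theorem}
We need a version of the Nash-Moser theorem in which the linearization is inverted only up to an error proportional to the value of the map. The same kind of theorem is used in \cite{Do}.

\begin{thm}[{\cite[Thm.~III.3.3.1]{Ha}}]\label{NM}
Let $\mathbb T,\mathbb X,\mathbb Y$ be tame Fr\'echet spaces, and let $P$ be a smooth tame map from a neighborhood $\mathcal U$ of the origin in $\mathbb T\times\mathbb X$ to $\mathbb Y$, with $P(0)=0$. Write $DP$ for its derivative in the $\mathbb X$ directions. Suppose there are smooth tame maps $V:\mathcal U\times\mathbb Y\to\mathbb X$ and $Q:\mathcal U\times\mathbb Y\times\mathbb Y\to\mathbb Y$, respectively linear and bilinear in the $\mathbb Y$ variables, such that
\[
DP(x)V(x)e=e+Q(x)\{P(x),e\}.
\]
Then there is a smooth tame map $t\mapsto\beta(t)\in\mathbb X$, defined near $0\in\mathbb T$, with $\beta(0)=0$ and $P(t,\beta(t))=0$.
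\end{thm}

\section{Deformations of Singular Lagrangians}\label{deformations}

In this section we construct a chart on the space of singular Lagrangians near $X$. An ambient symplectomorphism moves the singular set and its cones, and the remaining displacement is the graph of an exact one-form which decays at $S$. The cone is not assumed to be stable.

\subsection{Reduction to a Fixed Symplectic Form}\label{moser}
The set $X$ is compact and locally contractible. It therefore has a neighborhood $U$ which retracts onto $X$ by a map homotopic in $M$ to the inclusion of $U$. By \eqref{cohom}, each $\omega^s$ is exact on $U$, and after shrinking $U$ the primitives may be chosen to depend smoothly on $s$. Moser's argument gives embeddings of a smaller neighborhood which pull $\omega^s$ back to $\omega$. We may thus assume from now on that
\[
\omega^s=\omega=d\lambda\quad\text{on }U.
\]
The flow \emph{generated by} a closed one-form $\zeta$, or by a function $H$, is that of the vector field $Y$ with $Y\hook\omega=\zeta$, or $Y\hook\omega=dH$.

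\subsection{Fiberwise Hamiltonian Motions of the Edge}
By the isotropic neighborhood theorem \cite{We}, a neighborhood $\mathcal N$ of $S$ is symplectomorphic to a neighborhood of the zero section in $T^*S\oplus E$, compatibly with the splitting $TM|_S=TS\oplus JTS\oplus E$. Coordinates $y$ on $S$ and a unitary trivialization of $E$ then extend to Darboux coordinates $(y,\eta,z)$, with
\[
\omega=\sum dy_i\wedge d\eta_i+\omega_{\C^n},\qquad S=\{\eta=0,\ z=0\}.
\]
The projection $(y,\eta,z)\mapsto(y,z)\in E$ is globally defined, and $\{z=0\}$ is identified with a neighborhood of $S$ in $T^*S$. A Hamiltonian $H(y,z)$ pulled back from $E$ leaves $y$ fixed, moves $z$ by the flow of $H(y,\cdot)$ on $E_y$, and has $\dot\eta=-\del_yH$.

Fix a cutoff function $\chi$ supported in $\mathcal N$ and equal to $1$ near $S$, whose restriction to $X'$ is supported in the collar. Choose closed one-forms $\zeta_a$ on $U$, linear in $a\in H^1(X;\R)$, which represent $a$ on $X$. After adding exact forms we may assume that near $S$ they are pulled back from $S$. Let $\mathfrak m_y\subset\mathfrak{su}(E_y)$ be the orthogonal complement of the stabilizer algebra of $C_y$, and set
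\[
\D=C^\infty(S;\R\oplus E^*\oplus\mathfrak m).
\]
To small $s$, $a$ and $\xi=(c,\ell,R)\in\D$ we associate a symplectomorphism $\Phi=\Phi_1\circ\Phi_2$, defined near $X$.

The first factor moves the edge. Let $\Phi_1^t$ be the flow generated by $\zeta_a+d\big(\chi(c+\ell)\big)$, and let $\Phi_1=\Phi^1_1$. Near $S$ this flow fixes $y$ and sends $z$ to $z+tb(y)$, where $b\hook\omega=\ell$ on $E_y$.

The second factor adjusts the cones. Put $(J',\Omega')=\Phi_1^*(J^s,\Omega^s)$. For $y\in S$, identify $E_y$ with the symplectic reduction $T_yS^\omega/T_yS$. It inherits a complex structure $J'_y$ from the $J'$-invariant complement of $T_yS$ in $T_yS^\omega$. It also inherits the complex volume form $\Omega'_y=\Omega'(e_1,\dots,e_k,\cdot)$, where $e_i$ is a basis of $T_yS$. We call $(J'_y,\Omega'_y)$ the \emph{reduction} of $(J',\Omega')$, and write $(J_y,\Omega_y)$ for that of $(J,\Omega)$. Letting $r\to0$ in $\im\Omega|_{X'}=0$ shows that $\im\Omega_y$ vanishes on $C_y$.

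The linear map $(-J'_yJ_y)^{1/2}$ is symplectic and intertwines $J_y$ with $J'_y$. It therefore pulls $\Omega'_y$ back to a complex multiple of $\Omega_y$, by a factor close to $1$. Hence there is a unique small $\vartheta(y)$ such that
\[
\Lambda_0=(-J'_yJ_y)^{1/2}e^{\vartheta J_y}\qquad\text{satisfies}\qquad\Lambda_0^*\Omega'_y=\rho(y)\,\Omega_y,\quad\rho(y)>0 .
\]
Neither $\Lambda_0$ nor $\rho$ depends on the basis $e_i$. Set $\Lambda=\Lambda_0e^R$, and let $q=\mu(\log\Lambda)$ be its fiberwise quadratic Hamiltonian. Let $\Phi_2^t$ be the flow generated by $\chi q$, and let $\Phi_2=\Phi_2^1$.

\begin{lm}\label{Philem}
The map $\Phi$ depends smoothly and tamely on $(s,a,\xi)$ and is the identity at the origin. Moreover:
\begin{enumerate}
\item[(A)] The reduction of $\Phi^*(J^s,\Omega^s)$ at $y\in S$ is $(J_y,\rho(y)\Omega_y)$.
\item[(B)] For a variation $\dot\xi$ with $s$ and $a$ fixed, the vector field $\Phi_*^{-1}\dot\Phi$ has a Hamiltonian $H$, depending smoothly and tamely on all variables, which near $S$ equals
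\begin{equation}\label{Hform}
H=\big(\dot c+\tfrac12\dot\ell(b)\big)+\dot\ell(\Lambda z)+\mu(\Lambda^{-1}\dot\Lambda).
\end{equation}
\end{enumerate}
\end{lm}

\begin{proof}
Tameness holds because $\Lambda_0(y)$ is a smooth function of $s$ and the $1$-jet of $\Phi_1$ at $y$. Near $S$ we have $\Phi_2(y,\eta,z)=(y,\eta+O(|z|^2),\Lambda z)$. So $\Phi_2$ fixes $S$ and acts on $T_yS\oplus E_y$ by $\mathrm{Id}\oplus\Lambda$. Since $e^R\in SU(E_y)$, this gives (A). For (B), the variation of constants formula gives
\[
H=\int_0^1\big(\chi(\dot c+\dot\ell)\big)\circ\Phi_1^t\circ\Phi_2\,dt+\int_0^1(\chi\dot q)\circ\Phi_2^t\,dt .
\]
Near $S$ the first integrand is $\dot c+\dot\ell(\Lambda z+tb)$. With $B=\log\Lambda$, the second is $\mu(e^{-tB}\dot Be^{tB})$, whose integral is $\mu(\Lambda^{-1}\dot\Lambda)$.
\end{proof}

\subsection{Lagrangian Graphs}
We next need a Lagrangian neighborhood theorem with uniform control near $S$. Let $\iota_0:X'\to M$ be the inclusion. Differences of maps into $M$ are taken in a fixed finite set of charts.

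\begin{lm}\label{graphs}
To each small one-form $\alpha\in\A^{1+\e}$ one can associate an embedding $\iota_\alpha:X'\to M$, equal to $\iota_0$ for $\alpha=0$, such that $\alpha\mapsto\iota_\alpha-\iota_0\in\A^{1+\e}$ is smooth and tame, and
\begin{equation}\label{graphid}
\iota_\alpha^*\omega=d\alpha,\qquad\iota_\alpha^*(\dot\iota_\alpha\hook\omega)=\dot\alpha
\end{equation}
for every variation $\dot\alpha$. Every map whose difference from $\iota_0$ is small in $\A^{1+\e}$ has the same image as $\iota_\alpha$ for some small $\alpha$.
\end{lm}

\begin{proof}
Moser's argument applied to $\exp_p^*\omega$ gives Darboux charts $\Upsilon_p:T_pM\to M$, smooth in $p\in M$, with $\Upsilon_p(0)=p$ and $d\Upsilon_p(0)=\mathrm{Id}$. On the bundle $JTX'$ define $\mathcal E(p,w)=\Upsilon_p(w)$. The closed form $\mathcal E^*\omega$ vanishes on the zero section and on every fiber. The fiberwise radial homotopy formula therefore gives a primitive which annihilates vertical vectors. Such a one-form is the pullback of the tautological form of $T^*X'$ by a fiber-preserving map $A:JTX'\to T^*X'$. Explicitly, if $w=\sum w^in_i(p)$ in a local orthonormal frame and $Y\in T_pX'$, then
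\[
A(p,w)(Y)=\int_0^1\omega\Big(\del_t\Upsilon_p(tw),\ Y\big[\Upsilon_p\big(t\textstyle\sum w^in_i(p)\big)\big]\Big)\,dt,
\]
where $Y$ differentiates in $p$. We may take $n_i\in\B$, so that its derivatives along \eqref{frame} lie in $r^{-1}\B$. It follows that $\widehat A(p,\widehat w)=r^{-1}A(p,r\widehat w)$ is bounded with all its derivatives in the sense of (2) in Section \ref{spaces}, and that $\widehat A=\widehat w\hook\omega+O(|\widehat w|^2)$. So $\widehat A(p,\cdot)$ is invertible on a ball of fixed radius, with the same bounds.

Set $\iota_\alpha=\mathcal E\circ A^{-1}\circ\alpha$. The identities \eqref{graphid} are the standard ones for sections of $T^*X'$. We have $\iota_\alpha-\iota_0=G(p,\alpha/r)\,\alpha$ with $G$ as in (2), which gives tameness. This difference has small Lipschitz norm, and the intrinsic and extrinsic distances on $X$ are comparable, so $\iota_\alpha$ is an embedding.

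Finally, after rescaling by $r^{-1}$ the map $\mathcal E$ is uniformly a local diffeomorphism on $\{|w|<cr\}$ for small $c$. A map close to $\iota_0$ therefore lifts to $p\mapsto(\pi(p),w(p))$, where $w$ and the displacement of $\pi$ are small in $\A^{1+\e}$. Then $\pi$ is a diffeomorphism close to the identity in the cylindrical metric, and we take $\alpha=A(\cdot,w\circ\pi^{-1})$.
\end{proof}

\subsection{The Special Lagrangian Operator}
For $x=(s,a,\xi,u)$ near the origin of $\R^d\times H^1(X;\R)\times\D\times\A^{2+\e}$, put
\[
\iota=\Phi\circ\iota_{du},\qquad X(x)=\iota(X')\cup\Phi(S).
\]
This set is Lagrangian. By Lemma \ref{Philem}(A) and Remark \ref{reparam}, it has edge singularities of type $C$ with respect to $J^s$. It is special Lagrangian exactly when $P(x)=0$, where
\[
P(x)\,\vol=\iota^*\im\Omega^s .
\]

\begin{prop}\label{Ptame}
$P$ is a smooth tame map into $\A^\e_0$.
\end{prop}

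\begin{proof}
The form $\Theta=\Phi^*\im\Omega^s$ is smooth across $S$ and depends smoothly and tamely on $(s,a,\xi)$. In Darboux coordinates on the collar,
\begin{equation}\label{localform}
\iota_{du}(y,z)=(y,0,z)+v,\qquad v\in\A^{1+\e}.
\end{equation}
By Lemma \ref{Philem}(A), the value of $\Theta$ at $(y,0,0)$ vanishes on $T_yS\oplus T_zC_y$. Taylor's formula then expresses $P$ as a linear combination of the components of $z$, $v$ and $dv$, with coefficients in $\B$ depending smoothly and tamely on $x$. All of these components lie in $\A^\e$. Finally, $\iota$ extends to a Lipschitz map of the cycle $X$ homotopic to the inclusion, so $\int P\,\vol=\int_X\im\Omega^s=0$.
\end{proof}

\subsection{Completeness of the Chart}
Hamiltonians are determined only up to a constant. To remove this ambiguity, fix $y_0\in S$ and let $\D_0=\{\xi\in\D:c(y_0)=0\}$.

\begin{prop}\label{complete}
Let $s$ be small, and let $\widetilde X$ be a special Lagrangian for $(J^s,\omega,\Omega^s)$ which has edge singularities of type $C$ and is near $X$. Then $\widetilde X=X(s,a,\xi,u)$ with $\xi\in\D_0$. The class $a$ is determined by $\widetilde X$. The parameters $(a,\xi,u)$ tend to zero as $(s,\widetilde X)$ approaches $(0,X)$, and they vary smoothly in smooth families.
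\end{prop}

\begin{proof}
\emph{Step 1: The flux.} The form $\lambda$ is closed on the regular part of $\widetilde X$. Near a singular point, any loop in the regular part is homotopic there to arbitrarily short ones. So $\lambda$ has local primitives, which are Lipschitz and extend to the edge. It thus defines a class in $H^1(\widetilde X;\R)\cong H^1(X;\R)$, and we set
\[
a=a(\widetilde X)=[\lambda|_{\widetilde X}]-[\lambda|_X].
\]
By Cartan's formula, the time-one flow generated by a closed form $\zeta$ adds $[\zeta]$ to this class. Likewise \eqref{graphid} shows that $\iota_\alpha^*\lambda-\iota_0^*\lambda-\alpha$ is exact on $X'$. Since $\Sigma$ is connected, $H^1(X;\R)\to H^1(X';\R)$ is injective. It follows that $X(s,a,\xi,u)$ has flux $a$, so our choice of $a$ is the only possible one.

\emph{Step 2: The edge.} The edge $\widetilde S$ is an isotropic section of $\mathcal N\to S$. Let $b(y)$ be its $z$-component, which determines $\ell$. The inverse of the time-one flow of $\ell$ carries $\widetilde S$ to an isotropic section of $\{z=0\}\subset T^*S$. This section is the image of $S$ under the time-one flow generated by a closed one-form on $S$. By Step 1 that form has class $a|_S$, so it equals $\zeta_a|_S+dc$ for some small $c$ with $c(y_0)=0$. The two flows commute near $S$, so $\Phi_1(S)=\widetilde S$. We are still free to add to $c$ a locally constant function vanishing at $y_0$.

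\emph{Step 3: The cones.} Let $\widetilde C_y\subset E_y$ be the reduction of the tangent cone of $\Phi_1^{-1}\widetilde X$ at $y$. Then $\Lambda_0^{-1}\widetilde C_y$ is a unitary image of $C_y$, close to $C_y$, on which $\im\Omega_y$ vanishes. The unitary orbit of $C_y$ is a compact manifold with local chart $(\vartheta,R)\mapsto e^{\vartheta J_y}e^RC_y$, where $R\in\mathfrak m_y$. The vanishing of $\im\Omega_y$ forces $\vartheta=0$. This determines a small smooth section $R$ with $\widetilde C_y=\Lambda C_y$.

\emph{Step 4: The graph.} The Lagrangian $\Phi^{-1}\widetilde X$ is near $X$ and has the same edge and the same tangent cones. By Remark \ref{reparam} and Lemma \ref{graphs}, its regular part is the image of $\iota_\alpha$ for a small closed form $\alpha\in\A^{1+\e}$. Its flux is zero, so $\alpha=du$ on $X'$. On the collar, $\int_0^r\alpha(\del_r)\,dr\in\A^{2+\e}$ is another primitive of $\alpha$. Hence $u$ lies in $\A^{2+\e}$ up to a locally constant function $c'$ on $S$, and we normalize $u$ so that $c'(y_0)=0$.

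Now replace $c$ by $c+tc'$, for $0\le t\le1$. This does not alter $\Phi$ near $S$. By \eqref{Hform}, $\Phi^{-1}\widetilde X$ moves by a Hamiltonian equal to $-c'$ near $S$. By \eqref{graphid}, the boundary value of $u$ becomes $(1-t)c'$. At $t=1$ we have $u\in\A^{2+\e}$, as required. Each step depends smoothly on $s$ and on the data $(\Psi,v)$ in \eqref{near}.
\end{proof}

\section{The Linearized Operator}\label{linear}

We now show that the linearization of $P$ is a scalar Laplacian, up to a term proportional to $P$, and we describe the behavior of solutions at the edge. Throughout, $x$ lies in a small neighborhood of the origin. A family of linear maps is called \emph{tame} if it is a smooth tame map jointly in $x$ and the linear variable.

\subsection{The Variation Formula}
Let $DP$ denote the derivative in $(\xi,u)$. Given a variation $(\dot\xi,\dot u)$, let $H$ be the Hamiltonian of Lemma \ref{Philem}(B) and put
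\[
F(\dot\xi)=H\circ\iota_{du}.
\]
Let $g$ be the metric induced by $\iota$ from $(J^s,\omega)$. Let $W=W(\dot\xi,\dot u)$ be the vector field on $X'$ given by the tangential part of $\dot\iota$. Finally, define $\psi>0$ and the operator $L$ by
\[
\psi\,\vol=\iota^*\re\Omega^s,\qquad Lf=-\dv(\psi\nabla^gf).
\]

\begin{lm}\label{variation}
We have
\begin{equation}\label{DP}
DP(\dot\xi,\dot u)=L\big(F(\dot\xi)+\dot u\big)+\dv(PW).
\end{equation}
The map $W$ is tame into $\B$. On variations with $\dot c=0$ and $\dot\ell=0$ it is tame into $r\B$.
\end{lm}

\begin{proof}
Put $f=F(\dot\xi)+\dot u$. By \eqref{graphid}, $\iota^*(\dot\iota\hook\omega)=df$. Since $\iota$ is Lagrangian, this means that $\dot\iota=\iota_*W-J^s\iota_*\nabla^gf$. Now \eqref{DP} follows from Cartan's formula and the identity $(J^sY)\hook\im\Omega^s=Y\hook\re\Omega^s$.

The components of $\dot\iota$ and of the tangential projection lie in $\B$. If $\dot c$ and $\dot\ell$ vanish, then $\dot\Phi$ vanishes on $S$, while $\dot\iota_{du}\in\A^{1+\e}$. So in this case $\dot\iota\in r\B$.
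\end{proof}

On $\mathbf C\setminus S$, consider the model operator
\[
N=(r\del_r)^2+(n-2)\,r\del_r-\Delta_\Sigma,\qquad\Delta_\Sigma\ge0,
\]
in which $y$ is only a parameter. Its \emph{indicial roots} are the numbers $\delta$ for which $\delta(\delta+n-2)$ is an eigenvalue of $\Delta_\Sigma$. There are none in $(2-n,0)$, and the nonnegative ones are the degrees for which $\HH_\delta\ne0$. We now regard $\HH_\delta$ as a vector bundle over $S$, and its sections as functions on the collar.

\begin{lm}\label{normalop}
On the collar, $r^2L=-\rho N+\mathcal R$. Here $\mathcal R$ is an operator of order two in $r\del_r,\del_\sigma,\del_y$, whose coefficients lie in $\A^\e$ and depend smoothly and tamely on $x$.
\end{lm}

\begin{proof}
We compute modulo $\A^\e$, using \eqref{localform} and Lemma \ref{Philem}(A). Then $\psi=\rho$, and $\vol$ is the product of a smooth density on $S$ with the volume form of $C_y$. Also $g$ is the restriction to $T_yS\oplus T_zC_y$ of the metric of $(\Phi^*J^s,\omega)$ at $y$. On covectors annihilating $T_yS$, the dual of this metric is the dual of the quotient metric, which by Lemma \ref{Philem}(A) is the original metric of $C_y$. So the terms of $r^2L$ in which no $\del_y$ appears are $-\rho N$. Every other term has a coefficient in $r\B\subset\A^\e$.
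\end{proof}

\subsection{Solvability in the Energy Space}

\begin{prop}\label{energy}
The operator $L:\A_0^{1-n/2}\to\A_0^{-1-n/2}$ is invertible, and its inverse is tame. Its kernel on $\A^{1-n/2}$ consists of the constants.
\end{prop}

\begin{proof}
In this proof $L^2$ is taken with respect to $\vol$. Let $\mathcal W$ be the completion of $C^\infty_c(X')$ in the norm $\|f\|_{L^2}+\|df\|_{L^2}$. It contains $\A^{1-n/2}$, and in particular the constants. Since $n\ge3$, Hardy's inequality in $r$ gives $\|f/r\|_{L^2}\le C\|f\|_{\mathcal W}$. Hence $\mathcal W$ embeds compactly in $L^2$, and because $X'$ is connected the Poincar\'e inequality holds. This proves the statement about the kernel.

If $e\in\A_0^{-1-n/2}$ then $re\in L^2$, so $e$ defines a bounded functional on $\mathcal W$ which annihilates constants. There is thus a unique $f\in\mathcal W$ of mean zero with
\begin{equation}\label{weak}
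\int\mathbf a(df,d\phi)=\int\mathbf e\,\phi\qquad\text{for all }\phi\in\mathcal W,
\end{equation}
where $\mathbf a=\psi g^{-1}\otimes\vol$ and $\mathbf e=e\,\vol$.

For higher regularity, choose finitely many vector fields $Z$ which span $TX'$ uniformly in the cylindrical metric. We take each to be either compactly supported or of the form $\chi_1(y)\chi_2(r)Y$ in a trivialization of $\mathbf C$. Here the $\chi_i$ are cutoffs, and $Y$ is $\del_{y_i}$, $r\del_r$, or a vector field on $\Sigma$. The bracket of $Z$ with a member of the frame \eqref{frame} is a combination of that frame with coefficients in $\B$. So the flow of $Z$ acts boundedly on $\mathcal W$, and $\mathcal L_Z$ preserves tensors of class $\B$. Pulling \eqref{weak} back by this flow and taking difference quotients shows that $Zf\in\mathcal W$, with
\[
\int\mathbf a(dZf,d\phi)=\int(\mathcal L_Z\mathbf e)\,\phi-\int(\mathcal L_Z\mathbf a)(df,d\phi).
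\]
Put $[f]_l=\sum_{|I|\le l}\|Z^If\|_{\mathcal W}$, and let $\|e\|_l$ be the norms of $\A^{-1-n/2}$. Iterating, and using $\|Zf\|_{L^2}\le C\|f\|_{\mathcal W}$ to control mean values, we obtain
\[
[f]_l\le C_l\Big(\|e\|_l+\sum_{i=1}^l\|\mathbf a\|_{C^i_b}[f]_{l-i}\Big).
\]
Induction and interpolation give $[f]_l\le C_l\big(\|e\|_l+\|\mathbf a\|_{C^l_b}\|e\|_0\big)$. By Hardy's inequality, $[f]_l$ controls the $l$-th norm of $\A^{1-n/2}$. The inverse therefore satisfies tame estimates. It is continuous in $x$ by the resolvent identity, and hence is a smooth tame map by \cite[Thm.~II.3.1.1]{Ha}.
\end{proof}

\subsection{Asymptotics at the Edge}
Once regularity along $S$ is known, the decay of solutions is governed by $N$ alone. Each use of $N$ below costs finitely many derivatives, which is harmless. The first lemma is the usual theory on a cone \cite{LM} with a parameter added.

\begin{lm}\label{model}
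If $\gamma$ is not an indicial root, then $N$ has a tame inverse $N_\gamma^{-1}$ on the space $\A^\gamma$ of the infinite cone bundle $\mathbf C\setminus S$. Suppose $2-n<\gamma<\gamma'$ are both non-indicial, and $w\in\A^{\gamma'}$ is supported in $r\le r_0$. Then
\[
N_\gamma^{-1}w=N_{\gamma'}^{-1}w+\sum_{\gamma<\delta<\gamma'}h_\delta,
\]
where $w\mapsto h_\delta\in C^\infty(S;\HH_\delta)$ is tame.
\end{lm}

\begin{proof}
Under the Mellin transform in $r$, the inverse becomes $(\tau(\tau+n-2)-\Delta_\Sigma)^{-1}$ on the line $\re\tau=\gamma$. This is uniformly bounded, and in a unitary trivialization it commutes with $\tau$, $\Delta_\Sigma$ and $\del_y$. So $N_\gamma^{-1}$ is bounded on each $r^\gamma H^l_b$. Moving the line to $\re\tau=\gamma'$ crosses simple poles at the roots $\delta$. The coefficients of the residues are constant multiples of $\int r^{-\delta}w\,\phi\;d\sigma\,dr/r$, for eigenfunctions $\phi$ of $\Delta_\Sigma$. Since $\delta<\gamma'$, their norms in $H^l(S)$ are bounded by the norm of $w$ in $r^{\gamma'}H^l_b$.
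\end{proof}

\begin{lm}\label{parametrix}
Let $\gamma\le2+\e$ be non-indicial. There is a tame family $K_\gamma:\A^{\gamma-2}\to\A^\gamma$ such that $LK_\gamma-\mathrm{Id}$ is tame into $\A^\e$.
\end{lm}

\begin{proof}
Put $K'e=-\chi N_\gamma^{-1}(\chi\rho^{-1}r^2e)$. By Lemma \ref{normalop}, $LK'e-e$ equals $r^{-2}\mathcal RK'e$ plus terms supported away from $S$. It therefore lies in $\A^{\gamma+\e-2}$. If $\gamma\ge2$ we are done. Otherwise we correct this error in the same way, using a non-indicial weight in $[\gamma+\e/2,\gamma+\e]$. The process ends after finitely many steps.
\end{proof}

\begin{defn}
Let $\delta\in[0,2]$ be an indicial root. A {\bf lift} of $\HH_\delta$ is a family of linear maps $G_\delta$, from $C^\infty(S;\HH_\delta)$ to functions on $X'$, such that
\[
h\mapsto G_\delta h-\chi h\in\A^{\delta+\e}\qquad\text{and}\qquad h\mapsto LG_\delta h\in\A^\e
\]
are tame.
\end{defn}

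\begin{prop}\label{decomp}
Suppose a lift is given for each indicial root in $[0,2]$. Then every $f\in\A^{1-n/2}$ with $Lf\in\A^\e$ has a unique decomposition
\begin{equation}\label{decompeq}
f=\sum_{0\le\delta\le2}G_\delta h_\delta+\dot u,\qquad h_\delta\in C^\infty(S;\HH_\delta),\quad\dot u\in\A^{2+\e}.
\end{equation}
The components are given by tame families of linear maps applied to the pair $(f,Lf)\in\A^{1-n/2}\times\A^\e$.
\end{prop}

\begin{proof}
For uniqueness, suppose $f=0$ and let $\delta$ be the least degree with $h_\delta\ne0$. By the choice of $\e$, every term other than $\chi h_\delta$ lies in $\A^{\delta+\e}$, which is a contradiction.

For existence, choose non-indicial weights $1-n/2=\gamma_0<\gamma_1<\dots<\gamma_I=2+\e$ with increments at most $\e$. Suppose $f\in\A^{\gamma_i}$ and $e=Lf\in\A^\e$. By Lemma \ref{normalop},
\[
w:=N(\chi f)=\chi\rho^{-1}(\mathcal Rf-r^2e)+[N,\chi]f\in\A^{\gamma_{i+1}}.
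\]
The interval $(\gamma_i,\gamma_{i+1})$ contains at most one root $\delta$, and if so then $0\le\delta\le2$. Lemma \ref{model} gives
\[
f=\chi h_\delta+\chi N^{-1}_{\gamma_{i+1}}w+(1-\chi^2)f,
\]
with the first term absent if there is no root. Since $\gamma_{i+1}<\delta+\e$, the function $f-G_\delta h_\delta$ lies in $\A^{\gamma_{i+1}}$. Its image under $L$ is $e-LG_\delta h_\delta\in\A^\e$. These formulas are tame in $(f,e)$, and after $I$ steps we obtain \eqref{decompeq}.
\end{proof}

\section{Cancelling the Obstruction}\label{cancel}

Assume now that $C$ is stable. The indicial roots in $[0,2]$ are then $0$, $1$ and $2$, and \eqref{restr} gives isomorphisms
\begin{equation}\label{iso}
\R\cong\HH_0,\qquad E^*\cong\HH_1,\qquad\mathfrak m\cong\HH_2 .
\end{equation}
The coefficients $h_\delta$ in \eqref{decompeq} are the obstruction to solving the linearized equation with the edge and its cones held fixed. We cancel them by constructing lifts out of the motions $\dot\xi$.

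\subsection{The Deformation Map}

\begin{lm}\label{jlem}
There are tame families $j_i:C^\infty(S;\HH_i)\to\D$, for $i=0,1,2$, whose sum is an isomorphism, such that $h\mapsto F(j_ih)-\chi h$ is tame into $\A^{i+\e}$. The image of $j_2$ consists of variations with $\dot c=0$ and $\dot\ell=0$.
\end{lm}

\begin{proof}
Using \eqref{iso}, set
\[
j_0h=(h,0,0),\qquad j_1h=\big(-\tfrac12h(\Lambda^{-1}b),\ h\circ\Lambda^{-1},\ 0\big).
\]
For a variation $(0,0,\dot R)$ the map $\Lambda_0$ does not change, so $\Lambda^{-1}\dot\Lambda=e^{-R}d\exp_R(\dot R)\in\mathfrak{su}(E)$. The bundle map $\dot R\mapsto\mu(\Lambda^{-1}\dot\Lambda)|_{\mathbf C}\in\HH_2$ is invertible at $R=0$ by \eqref{iso}, and hence for small $R$. Let $j_2$ be its inverse. The sum of the $j_i$ is triangular with invertible diagonal.

By \eqref{Hform}, the Hamiltonian of $j_ih$ is near $S$ a polynomial in $z$ with no terms of degree less than $i$, and its term of degree $i$ restricts to $h$ on $\mathbf C$. Substituting \eqref{localform} and using Taylor's formula gives $F(j_ih)-\chi h\in\A^{i+\e}$.
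\end{proof}

If $P(x)=0$, then \eqref{DP} and Proposition \ref{Ptame} show that $F\circ j_i$ is a lift. In general it is not, because a translation of the edge produces a term $\dv(PW)$ which lies only in $\A^{\e-1}$. We correct this with the parametrix $K=K_{1+\e}$. Write $W_ih=W(j_ih,0)$, and define
\[
G_ih=F(j_ih)+K\dv(P\,W_ih)\quad(i=0,1),\qquad G_2h=F(j_2h).
\]
By \eqref{DP},
\begin{equation}\label{LG}
\begin{split}
LG_ih&=DP(j_ih,0)+(LK-\mathrm{Id})\dv(P\,W_ih)\qquad(i=0,1),\\
LG_2h&=DP(j_2h,0)-\dv(P\,W_2h).
\end{split}
\end{equation}
All terms on the right are tame into $\A^\e$. This follows from Proposition \ref{Ptame}, Lemma \ref{parametrix}, and the fact that $W_2h\in r\B$. Since $K$ takes values in $\A^{1+\e}$, the $G_i$ are lifts.

\subsection{The Approximate Inverse}

\begin{prop}\label{approx}
The map $P$ satisfies the hypotheses of Theorem \ref{NM}, with
\[
\mathbb T=\R^d\times H^1(X;\R),\qquad\mathbb X=\D_0\times\A^{2+\e},\qquad\mathbb Y=\A^\e_0 .
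\]
If $P(x)=0$, then $V(x)$ is a two-sided inverse of $DP(x)$.
\end{prop}

\begin{proof}
Given $e\in\A_0^\e$ and $t\in\R$, apply Proposition \ref{decomp} to $f=L^{-1}e+t$. This gives $h_0,h_1,h_2$ and $\dot u$, and we put $\dot\xi=\sum j_ih_i$. At $x=0$ we have $G_01=\chi$, so the function $f=1$ gives $\dot\xi=(1,0,0)$. By continuity, for $x$ small there is a unique $t$, linear and tame in $e$, for which $\dot\xi\in\D_0$. With this choice of $t$, define $V(x)e=(\dot\xi,\dot u)$. It is tame by Propositions \ref{energy} and \ref{decomp}.

Applying $L$ to \eqref{decompeq} gives $e=\sum LG_ih_i+L\dot u$. Combining this with \eqref{LG} and \eqref{DP}, we find that $DP(\dot\xi,\dot u)=e+Q(x)\{P,e\}$, where
\[
Q(x)\{e',e\}=-\sum_{i=0,1}(LK-\mathrm{Id})\dv(e'\,W_ih_i)+\dv\big(e'\,W(j_2h_2,\dot u)\big).
\]
This is bilinear in $(e',e)$, and is a smooth tame map into $\A^\e$ by Lemmas \ref{variation} and \ref{parametrix}. It is the divergence of a bounded vector field, so its integral vanishes.

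Finally, suppose that $P(x)=0$ and $DP(\dot\xi,\dot u)=0$, with $\dot\xi=\sum j_ih_i\in\D_0$. By \eqref{DP} and Proposition \ref{energy}, $\sum G_ih_i+\dot u$ is a constant $t$. By uniqueness in Proposition \ref{decomp}, $(\dot\xi,\dot u)$ is the variation constructed above from $e=0$ and this $t$. The normalization forces $t=0$. So $DP(x)$ is injective, and its right inverse $V(x)$ is a two-sided inverse.
\end{proof}

\subsection{Proof of Theorem \ref{maina}}
By Proposition \ref{approx} and Theorem \ref{NM}, there is a smooth map $(s,a)\mapsto(\xi,u)$, vanishing at the origin, with $P(s,a,\xi,u)=0$. The sets $X_{s,a}=X(s,a,\xi,u)$ satisfy (I) and (II).

By Proposition \ref{complete}, (III) reduces to showing that for each small $(s,a)$ there is only one small solution in $\mathbb X$. Suppose that $x$ and $x+\beta$ are both solutions, with $\beta\in\mathbb X$. Taylor's formula and Proposition \ref{approx} give
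\[
\beta=-V(x)\int_0^1(1-t)\,D^2P(x+t\beta)\{\beta,\beta\}\,dt .
\]
The tame estimates for $V$ and $D^2P$, followed by interpolation, yield fixed $l$, $l'$ and $C$ such that
\[
\|\beta\|_l\le C\|\beta\|_{l+l'}^2\le C^2\,\|\beta\|_l\,\|\beta\|_{l+2l'} .
\]
Hence $\beta=0$ when $\|\beta\|_{l+2l'}$ is small. \qed

\section{The Obstruction for Unstable Cones}\label{unstable}

When $C$ is not stable, some of the coefficients in \eqref{decompeq} do not come from any motion of the edge. We show that perturbations of the K\"ahler form excite infinitely many of them.

\subsection{Proof of Theorem \ref{mainb}}
We work at $x=0$, where $\psi=1$ and $DP(\dot\xi,\dot u)=L(F(\dot\xi)+\dot u)$. Let $\mathcal O_\delta\subset\HH_\delta$ be the $L^2(\Sigma)$-orthogonal complement of the image of \eqref{restr}, and let $\mathcal O=\bigoplus_{\delta\le2}\mathcal O_\delta$. By hypothesis $\mathcal O$ has positive rank and $\dim S\ge1$. So $C^\infty(S;\mathcal O)$ is infinite-dimensional.

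On the image of \eqref{restr}, define lifts by $G_i=F\circ j_i$ as in Lemma \ref{jlem}. For a section $h$ of $\mathcal O_\delta$, Lemma \ref{normalop} gives $L(\chi h)\in\A^{\delta+\e-2}$, and we set
\[
G_\delta h=\chi h-K_{\delta+\e}L(\chi h).
\]
These too satisfy the conditions for a lift, by Lemma \ref{parametrix}. Define the continuous linear map
\[
\ob:\A^\e_0\longrightarrow C^\infty(S;\mathcal O)
\]
by taking the $\mathcal O$-components in the decomposition \eqref{decompeq} of $L^{-1}e$. Constants have no such components. Uniqueness of the decomposition therefore shows that $\ob\circ DP=0$, and that $\ob(LG_\delta h)=h$ for sections $h$ of $\mathcal O_\delta$. In particular $\ob$ is surjective.

Let $\varphi\in C^\infty_c(M\setminus S)$ and $\alpha_\varphi=d^c\varphi|_{X'}$. For the family $\omega^s=\omega+s\,dd^c\varphi$, we carry out the reduction of Section \ref{moser} with the vector fields $Y_s$ defined by $Y_s\hook\omega^s=-d^c\varphi$. These vanish near $S$, so $\Lambda_0$ is unaffected. The computation in Lemma \ref{variation} then gives $\del_sP(0)=\dv\alpha_\varphi^\sharp$.

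Suppose that a smooth family $X_s$ exists. By Proposition \ref{complete}, it is given by a smooth path $(s,a_s,\xi_s,u_s)$ of zeros of $P$. Differentiating at $s=0$ and applying $\ob$ shows that
\begin{equation}\label{cond}
\ob(\dv\alpha_\varphi^\sharp)\in\ob\big(\del_aP(0)\,H^1(X;\R)\big).
\end{equation}
The space on the right is finite-dimensional and independent of $\varphi$. Let $\mathcal K$ be the closed subspace of those $\varphi$ which satisfy \eqref{cond}.

Since $X'$ is Lagrangian, $\alpha_\varphi$ is determined by the normal derivative of $\varphi$, and it can be any compactly supported one-form on $X'$. Since $X'$ is connected, $\dv\alpha_\varphi^\sharp$ can be any compactly supported function of integral zero. These are dense in $\A_0^\e$. Hence $\varphi\mapsto\ob(\dv\alpha_\varphi^\sharp)$ has dense range in $C^\infty(S;\mathcal O)$, and so has infinite rank. It follows that $\mathcal K$ has infinite codimension. \qed

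\subsection{Proof of Corollary \ref{syz}}
We check that the example \eqref{example} has the required properties. On the regular part of $Y_n$, write $w=it$ and $z_j=\varrho e^{i\theta_j}$. Then
\[
\varrho^n=2\sin(t/2),\qquad\theta_1+\dots+\theta_n\equiv(\pi+t)/2\pmod{2\pi},\qquad0<t<2\pi .
\]
The K\"ahler form restricts to $\varrho\,d\varrho\wedge\sum d\theta_j=0$. Also
\[
\Omega=\pm i^{-n}\,dw\wedge d\log z_1\wedge\dots\wedge d\log z_{n-1}
\]
restricts to the real form $\pm dt\wedge d\theta_1\wedge\dots\wedge d\theta_{n-1}$. So $Y_n$ is special Lagrangian.

Near $t=0$, the set $Y_n$ is the image of the Harvey-Lawson cone
\[
C_n=\{|z_1|=\dots=|z_n|,\ z_1\cdots z_n\in i\R_{\ge0}\}
\]
under $z\mapsto e^{it/2n}z$, where $t$ is a smooth function of $r$ with $t=O(r^n)$. The same holds near $t=2\pi$ with a unitary image of $C_n$. Thus $X=Y_n\times Z$ has edge singularities of type $C_n$ along two copies of $Z$. Since $Y_n$ is the suspension of $T^{n-1}$, we have $b_1(X)=b_1(Z)$.

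The cone $C_3$ is stable \cite[\S3.2]{J2}, so Theorem \ref{maina} gives (A). On the flat link of $C_n$, the function $\re(z_1z_2)$ is an eigenfunction with eigenvalue $2n-4$. For $n\ge4$ this lies strictly between $n-1$ and $2n$, so it gives a harmonic function of degree strictly between $1$ and $2$. Thus $C_n$ is not stable, and Theorem \ref{mainb} gives (B). \qed

\end{document}
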